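\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\cd}{\check\delta}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Gap labels for interacting electrons in three dimensions via monopoles}
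\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a gap-labeling theorem for interacting electrons in three-dimensional aperiodic media. For independent electrons, $K$-theory confines the density of an insulator to the frequency module of the underlying tiling. We reach the same conclusion for every gapped, charge-conserving ground state which is \emph{invertible} (free of topological order), however strong the interaction. More generally, for any compact hull and any constant magnetic field, the density is given by the Ruelle--Sullivan images of two integral cohomology classes, of degrees three and one. For a crystal this is a Lieb--Schultz--Mattis theorem in infinite volume. For incommensurate potentials it proves a filling rule predicted by Else, Huang, Prem and Gromov. The proof constructs the superselection sector of a magnetic monopole and identifies the density with a $3$-cocycle which arises when the monopole is translated.
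\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The subject of this paper is the density of electrons in an insulator whose atoms sit on an aperiodic tiling of $\bR^3$. We work with lattice models. The interaction may be arbitrarily strong, provided it decays exponentially and conserves charge, and there may be a constant magnetic field. Section \ref{sec:background} collects the definitions and states the theorem.

The question comes from Bellissard's gap-labeling program \cite{Be}. When the electrons do not interact, an insulator is given by a spectral projection in the $C^*$-algebra of the tiling, and its density is the trace of that projection. The gap-labeling conjecture places this trace in the frequency module, the image of $\check H^d(\Omega;\bZ)$ under the Ruelle--Sullivan map of the tiling space $\Omega$. For $d=3$ this was proved by Bellissard, Kellendonk and Legrand \cite{BKL}, and Benameur and Mathai \cite{BM} added a magnetic field. The proofs proposed for higher dimensions rest on an integrality property of the Chern character, which Liu, Rosenberg and Trevi\~no \cite{LRT} showed can fail when $d=4$. Matui \cite{Ma} has since obtained the conjecture up to a factor of two for $d=4,5$.

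All of this concerns independent electrons. An interacting ground state, such as a Mott insulator, comes with no spectral projection and no $K$-theory class. So even in the physical dimension these results do not say at which densities a quasicrystal can be an insulator. Else, Huang, Prem and Gromov \cite{EHPG} predicted from an effective field theory that integral cohomology still gives the answer for invertible states. The rigorous higher-dimensional theorems of Lieb--Schultz--Mattis type \cite{Ha,NS,BBDF} work on finite tori, which an aperiodic tiling does not provide. In infinite volume, flux insertion has been used in the plane to quantize the Hall conductance \cite{KS1,BST}. The work closest to ours is that of Artymowicz, Kapustin and Sopenko \cite{AKS}, who prove integrality of the two-dimensional Thouless pump using the Berry phase of a flux. In three dimensions a flux is an infinite line, and it need not define a vector in the Hilbert space of the ground state.

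We deal with this by letting the line end on a magnetic monopole. Our main results are the following.
\begin{enumerate}
\item The density of an invertible insulator in a magnetic field $\Theta$ equals $C_\mu(a)+\Theta\wedge C_\mu(b)$, where $C_\mu$ is the Ruelle--Sullivan map, $a\in\check H^3(\Omega;\bZ)$ and $b\in\check H^1(\Omega;\bZ)$ (Theorem \ref{thm:main}). The hull can be any compact metrizable space.
\item For tilings of finite local complexity and zero field, these densities generate exactly the frequency module. We also obtain filling rules for crystals and incommensurate potentials (section \ref{subsec:labels}).
\item The monopoles of an invertible insulator form a single irreducible sector, which varies continuously over the hull (section \ref{sec:monopoles}).
\end{enumerate}

Several ideas are borrowed. The dressed charge and the flux insertion of section \ref{sec:flux} come from \cite{Ha,BBDF,KS1,KS2}. Extracting a cocycle from truncated symmetries is due to Else and Nayak \cite{EN}, and cutting a one-dimensional invertible state to get a class of degree three appears in \cite{AKS}. On the physical side, Jackiw \cite{Ja} related Dirac quantization to associativity of translations, and Song, He, Vishwanath and Wang \cite{SHVW} related translations of a monopole to electric polarization.

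Invertibility cannot be dropped (Example \ref{ex:fractional}). We prove nothing about dimensions $d\ge4$.

\section{Tiling spaces and their insulators}
\label{sec:background}

Here we set up the topology and the many-body formalism. We write $\ee(t)=e^{2\pi it}$. A quantity is $O(r^{-\infty})$, or \textbf{decays rapidly}, if it is at most $C_k(1+r)^{-k}$ for every $k$.

\subsection{Hulls and frequencies}
Let $X$ be a compact metrizable space with three commuting homeomorphisms $T_1,T_2,T_3$, and put $\tau_jf=f\circ T_j^{-1}$. The \textbf{hull} is the suspension $\Omega=X\times_{\bZ^3}\bR^3$. The space of a cubical tiling has this form with $X$ a subshift. More generally, tiling spaces of finite local complexity are homeomorphic to suspensions with $X$ totally disconnected \cite{SW}.

The cohomology of a $\bZ^3$-module $M$ is computed by the Koszul complex $\bigwedge^*\bZ^3\otimes M$ with differential $\delta=\sum_je_j\wedge(\tau_j-1)$. The group $\check H^*(\Omega;\bZ)$ is the equivariant sheaf cohomology of $X$. Including $\bZ$ in the fine sheaf of continuous real functions on $X$, and integrating against an invariant probability measure $\mu$, gives the \textbf{Ruelle--Sullivan map} \cite{KP}
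\[
C_\mu\colon\check H^k(\Omega;\bZ)\longrightarrow H^k(\bZ^3;C(X,\bR))\longrightarrow\textstyle\bigwedge^k\bR^3.
\]
It is natural for equivariant maps. We identify $\bigwedge^3\bR^3$ with $\bR$. If $X$ is totally disconnected, then $\check H^*(\Omega;\bZ)=H^*(\bZ^3;C(X,\bZ))$ and $C_\mu$ integrates cocycles. In that case $C_\mu(\check H^3(\Omega;\bZ))=\mu(C(X,\bZ))$ is the \textbf{frequency module}.

\subsection{Electrons on a lattice}
Let $\cA$ be the CAR algebra generated by annihilation operators $a_{v,k}$, with $v\in\bZ^3$ and $1\le k\le m$. The \textbf{charge} at $v$ is $q_v=\sum_ka_{v,k}^*a_{v,k}$. The \textbf{gauge action} is $\gamma_\theta(a^*_{v,k})=e^{i\theta}a^*_{v,k}$, and $\gamma_\pi$ is the grading. Tensor products are graded, and \textbf{homogeneous} means even or odd. The empty state is denoted $\vac$. For $V\subset\bZ^3$, let $\cA_V$ be the subalgebra generated in $V$ and $\bE_V$ the trace-preserving conditional expectation onto it. An element is \textbf{local} if it lies in $\cA_V$ for some finite $V$. We use the maximum norm on $\bZ^3$, with balls $B_r(v)$ and $B_r=B_r(0)$.

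A bounded family $(A_v)$ is \textbf{almost local} if $\|A_v-\bE_{B_r(v)}A_v\|=O(r^{-\infty})$ uniformly in $v$. The same term applies to a single element, with $v=0$. An even automorphism $\alpha$ is \textbf{quasi-local} if the families $\alpha^{\pm1}(a_{v,k})$ are almost local.

Let $c$ range over the Majorana generators $a+a^*$ and $i(a-a^*)$. The map $\bE_V$ is the average over all sign changes of the $c$ located outside $V$. Hence for homogeneous $A$,
\begin{equation}\label{eq:average}
\|A-\bE_VA\|\le\sum_{c\text{ outside }V}\|[c,A]\|,
\end{equation}
where the commutator is graded. Apply this to $\alpha(A)$ and move $\alpha$ onto $c$. For quasi-local $\alpha$ we get
\begin{equation}\label{eq:QL}
\|\alpha(A)-\bE_{V'}\alpha(A)\|\le\|A\|\sum_{u\notin V'}O(\dist(u,V)^{-\infty}),\qquad A\in\cA_V.
\end{equation}
So quasi-local automorphisms form a group and preserve almost locality.

Put $\cB=C(X,\cA)$. All the notions above apply to $\cB$, with bounds uniform in $x\in X$. A \textbf{magnetic field} is a real skew-symmetric matrix $\Theta$, also viewed as $\sum_{i<j}\Theta_{ij}e_i\wedge e_j$. The \textbf{magnetic translations} are the automorphisms of $\cB$ given by
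\[
\tau_j(f\,a^*_{v,k})=e^{\pi i(\Theta v)_j}\,\tau_j(f)\,a^*_{v+e_j,k},\qquad f\in C(X).
\]
Writing $[s,t]=sts^{-1}t^{-1}$ in a group, we have $[\tau_i,\tau_j]=\gamma_{ij}$, where $\gamma_{ij}:=\gamma_{2\pi\Theta_{ij}}$.

A weak$^*$ continuous \textbf{family of states} $x\mapsto\phi_x$ is regarded as a map $\phi\colon\cB\to C(X)$. An automorphism $t$ of $\cB$ preserving $C(X)$ acts on families on the right, by $\phi\cdot t=t^{-1}\circ\phi\circ t$.

\subsection{Invertible insulators}
A \textbf{Hamiltonian} is a formal sum $\sum_vh_v$ of self-adjoint gauge-invariant elements of $\cB$ with $\tau_jh_v=h_{v+e_j}$ and $\|h_v-\bE_{B_r(v)}h_v\|\le Ce^{-r/C}$. The chemical potential is included in $h_v$. It generates a time evolution $\varsigma_t$ of $\cB$, which commutes with $\gamma$ and the $\tau_j$.

\begin{definition}
An \textbf{insulator} is a family of states $\omega$, invariant under $\gamma$, $\varsigma$ and the $\tau_j$, with a uniform gap $\Delta>0$. That is, in the GNS representation of each $\omega_x$, the generator of $\varsigma$ has spectrum in $\{0\}\cup[\Delta,\infty)$, and its kernel is spanned by the cyclic vector. The \textbf{density} is
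\[
\rho_\mu=\int_X\omega_x(q_0)\,d\mu(x).
\]
\end{definition}

\begin{definition}
The insulator is \textbf{invertible} if there is a second lattice CAR algebra $\cA'$ with the following property. For each $x$ there are an even state $\omega'_x$ of $\cA'$ and a quasi-local automorphism $\alpha_x$ of $\cA\otimes\cA'$, with bounds independent of $x$, such that
\[
(\omega_x\otimes\omega'_x)\circ\alpha_x=\vac.
\]
\end{definition}

This is Kitaev's notion, as in \cite{KS1,AKS}, except that we do not require $\alpha_x$ to be generated by a Hamiltonian. The pair $(\omega_x',\alpha_x)$ need not conserve charge, respect translations, or depend continuously on $x$. Any product of even pure on-site states could replace $\vac$.

\begin{remark}
It is enough that one $\omega_{x_0}$ be invertible, if $x_0$ has dense orbit. Indeed, translating $(\omega'_{x_0},\alpha_{x_0})$ preserves the bounds. Under fixed bounds the elements $\alpha^{\pm1}(a_{v,k})$ lie in norm-compact sets, so one can pass to limits along subsequences.
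\end{remark}

\begin{example}[Independent electrons]\label{ex:free}
Take a covariant one-particle Hamiltonian of finite range with $0$ in a spectral gap, and let $P_x$ be its negative spectral projection. The associated quasi-free states form an insulator, and $\rho_\mu$ is the integrated density of states in the gap. Let $\omega'_x$ be the quasi-free state of $1-P_x$. The unitary $\left(\begin{smallmatrix}P_x&1-P_x\\1-P_x&P_x\end{smallmatrix}\right)$ conjugates $P_x\oplus(1-P_x)$ to $1\oplus0$, and its matrix entries decay exponentially. Its Bogoliubov automorphism is therefore quasi-local, and $\omega$ is invertible.
\end{example}

\subsection{The gap-labeling theorem}

\begin{theorem}\label{thm:main}
Let $\omega$ be an invertible insulator over a compact metrizable $\bZ^3$-space $X$, in a magnetic field $\Theta$. There are classes $a\in\check H^3(\Omega;\bZ)$ and $b\in\check H^1(\Omega;\bZ)$ such that
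\[
\rho_\mu=C_\mu(a)+\Theta\wedge C_\mu(b)
\]
for every invariant probability measure $\mu$ on $X$.
\end{theorem}

The proof occupies the rest of the paper.

\section{Flux lines}
\label{sec:flux}

In this section we insert a unit of flux along the third coordinate axis and construct automorphisms which translate its upper half. Only the gap is used here, not invertibility.

\subsection{Paths of automorphisms}
A \textbf{generator} is a family $G=(G_v(s))$ of self-adjoint gauge-invariant elements of $\cB$, continuous in $s\in[0,2\pi]$ and almost local uniformly in $s$. It defines derivations $[G(s),A]=\sum_v[G_v(s),A]$ on almost local elements. We use the following consequence of the Lieb--Robinson bounds (\cite{NSY}; see also \cite[Appendix E]{KS2}). There is a unique path $\alpha=(\alpha_s)$ of uniformly quasi-local, $C(X)$-linear automorphisms with
\[
\alpha_0=\mathrm{id},\qquad\tfrac{d}{ds}\alpha_s(A)=\alpha_s(i[G(s),A]),
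\]
and it is the pointwise limit of the inner paths generated by finite partial sums of $G$.

If $G'$ generates $\beta$, differentiation shows that
\begin{equation}\label{eq:quotient}
\alpha\beta^{-1}\text{ is generated by the terms }\beta_s\bigl(G_v(s)-G'_v(s)\bigr).
\end{equation}
So these paths form a group $\cP$ under pointwise composition. Let $\cG$ be the group generated by $\cP$ and the constant paths $\tau_j$ and $\gamma_\theta$. The $\gamma_\theta$ are central in $\cG$.

We say that $G$ is \textbf{concentrated near} $V$ if $\|G_v(s)\|=O(\dist(v,V)^{-\infty})$. Let $\cP(V)$ be the set of paths having such a generator.

A self-adjoint $A\in\cB$ is \textbf{sharp} in a family $\phi$, with value $f\in C(X)$, if $\phi((A-f)^2)=0$. A path whose generating terms are all sharp in $\phi$ preserves $\phi$, as one sees from the finite partial sums. A $C(X)$-linear automorphism preserving $\phi$ preserves sharpness and values. Every gauge-invariant operator has the empty state as an eigenvector. Hence \emph{$\vac$ is invariant under $\cG$ and multiplicative on gauge-invariant elements}. This character will fix all our phases.

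\begin{lemma}\label{lem:paths}
\leavevmode
\begin{enumerate}
\item[(a)] If $\alpha\in\cP(V)$ and $A\in\cA_D$, then $\|\alpha_s(A)-A\|\le\|A\|\sum_{u\in D}O(\dist(u,V)^{-\infty})$.
\item[(b)] $\cP(V)$ is a normal subgroup of $\cG$. Paths whose generators differ by a generator concentrated near $V$ are congruent modulo $\cP(V)$.
\item[(c)] Each generator $G$ has a replacement $G^\natural$ with the same derivations and translation symmetries, such that $G^\natural$ is concentrated near $V$ whenever some generator with these derivations is. Consequently $\cP(V)\cap\cP(V')=\cP(V\cap V')$ if $V,V'$ are intersecting products of intervals.
\item[(d)] If $\alpha\in\cP(\{0\})$, then $\alpha_{2\pi}=\Ad u$ for an almost local gauge-invariant unitary $u\in\cB$ with $\vac(u)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $G$ is concentrated near $V$, then $\|G_v-\bE_{\{u\}^c}G_v\|$ decays rapidly both in $|u-v|$ and in $\dist(v,V)$. Its sum over $v$ is therefore $O(\dist(u,V)^{-\infty})$. Since $\bE_{D^c}G_v$ commutes with $\cA_D$, we obtain the stated bound for $\|[G,A]\|$. Now integrate in $s$.

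(b) The subgroup property and the last assertion follow from \eqref{eq:quotient}. Let $\beta\in\cP(V)$ and $\alpha\in\cP$. By (a), the generator \eqref{eq:quotient} of $\alpha\beta^{-1}$ differs from $G$ by one concentrated near $V$. So $\alpha\beta^{-1}\alpha^{-1}\in\cP(V)$. Conjugation by $\tau_j$ moves $V$ a bounded distance, which does not change $\cP(V)$.

(c) Order $\bZ^3$ lexicographically and put
\[
G^\natural_u=\sum_v(\bE_{\le u}-\bE_{<u})G_v=\sum_v\bE_{\le u}\bigl(G_v-\bE_{\{u\}^c}G_v\bigr).
\]
The summands decay rapidly in $|u-v|$ and are almost local at $v$, so $G^\natural$ is a generator. For fixed $v$ they telescope to $G_v$ minus its trace, so the derivations agree. The averaging that gave \eqref{eq:average} shows that $\|G_u^\natural\|\le\sum_{c\text{ at }u}\|[G,c]\|$. The right side depends only on the derivation, and it was estimated in (a). Finally, for products of intervals $\dist(v,V\cap V')$ is the larger of $\dist(v,V)$ and $\dist(v,V')$.

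(d) The sum $G(s)=\sum_vG_v(s)$ converges to an almost local element. Solve $U_s'=iU_sG(s)$ with $U_0=1$, and take $u=\vac(U_{2\pi})^{-1}U_{2\pi}$.
\end{proof}

\subsection{The dressed charge}

\begin{lemma}\label{lem:dressed}
There is a time-independent generator $(\bar q_v)$, with $\tau_j\bar q_v=\bar q_{v+e_j}$, which has the same derivation as $(q_v)$. Each $\bar q_v$ is sharp in $\omega$ with value $\omega(q_v)$, and $\vac(\bar q_v)=0$.
\end{lemma}

\begin{proof}
Choose a real Schwartz function $w$ of integral $1$ whose Fourier transform is supported in $(-\Delta,\Delta)$. Put $\bar q_v=\int w(t)\varsigma_t(q_v)\,dt$. For exponentially decaying interactions, the Lieb--Robinson bound \cite{NSY} approximates $\varsigma_t(q_v)$ in $\cA_{B_r(v)}$ up to $Ce^{C|t|-r/C}$. So $(\bar q_v)$ is almost local. By the spectral theorem and the gap, $\bar q_v$ multiplies the GNS vector of $\omega_x$ by $\omega_x(q_v)$. Also $\vac(\varsigma_t(q_v))=0$.

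Since $\varsigma_t$ commutes with $\gamma$, we have $\sum_v[\varsigma_t(q_v),A]=\sum_v[q_v,A]$ for local $A$. The sum of the norms grows at most polynomially in $t$, so we may integrate against $w$.
\end{proof}

Let $\gamma^V$ and $\bar\gamma^V$ be the paths generated by the $q_v$ and by the $\bar q_v$ with $v\in V$. Then $\gamma^V_{2\pi}=\mathrm{id}$, and $\bar\gamma^V$ preserves $\omega$.

\subsection{Inserting and moving the flux}
We need the following subsets of $\bZ^3$:
\begin{gather*}
E=\{v_1\ge0\},\qquad E'=E+e_1,\qquad\Pi=E\setminus E',\qquad S=\{v_2\le0\},\\
F=\Pi\cap\{v_2\ge0\},\qquad F'=F+e_2,\qquad\ell=F\cap S=F\setminus F',\qquad\ell_\pm=\ell\cap\{\pm v_3\ge0\}.
\end{gather*}
Thus $\ell$ is the third axis, and $F$ is a half-plane bounded by it.

Put $K=(1_E(\bar q-q))^\natural$. By Lemma \ref{lem:dressed} its derivation is also that of $1_{E^c}(q-\bar q)$. So $K$ is concentrated near both $E$ and $E^c$, hence near $\Pi$. Let $\nu\in\cP$ be generated by the terms $1_E(v)q_v+1_{\{v_2\ge0\}}(v)K_v$. It commutes with $\tau_3$, and
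\begin{equation}\label{eq:nu}
\nu\equiv\bar\gamma^E\bmod\cP(S),\qquad\nu\equiv\gamma^E\bmod\cP(F).
\end{equation}
The \textbf{flux line} is the gauge-invariant family $\psi=\omega\cdot\nu_{2\pi}$.

For $v\in\Pi$ put $r_v(s)=\bar\gamma^{E'}_s(\bar q_v)$. This is sharp in $\omega$ with value $\omega(q_v)$, and sharp in $\vac$ with value $0$. Moreover $\tau_jr_v=r_{v+e_j}$ for $j=2,3$. For $V\subset\Pi$, let $R^V$ be generated by the $r_v$ with $v\in V$. It preserves $\omega$, and $R^\Pi=\bar\gamma^E(\bar\gamma^{E'})^{-1}$ by \eqref{eq:quotient}. The path $\sigma=R^F\gamma^{\Pi\setminus F}$ commutes with $\tau_3$, its endpoint preserves $\omega$, and
\begin{equation}\label{eq:sigma}
\sigma\equiv\bar\gamma^E(\bar\gamma^{E'})^{-1}\bmod\cP(S),\qquad\sigma\equiv\gamma^E(\gamma^{E'})^{-1}\bmod\cP(F).
\end{equation}

Now define
\[
\tau_1'=\nu^{-1}\sigma\tau_1\nu,\qquad\tau'_2=\nu^{-1}\tau_2\nu,\qquad\tau_3'=\nu^{-1}\tau_3\nu=\tau_3.
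\]
Their endpoints preserve $\psi$. By \eqref{eq:nu} and \eqref{eq:sigma}, $\tau_j'\equiv\tau_j$ modulo both $\cP(S)$ and $\cP(F)$. Hence $\tau'_j\tau_j^{-1}\in\cP(\ell)$. For $j=1,2$, take a generator of this path concentrated near $\ell$ and delete the terms with $v_3<0$. Call the resulting path $\beta_j$. Put $t_j=\beta_j\tau_j$ and $t_3=\tau_3$. Then
\begin{equation}\label{eq:t}
t_j\equiv\tau_j\bmod\cP(\ell_+),\qquad t_j\equiv\tau'_j\bmod\cP(\ell_-).
\end{equation}
Finally, put
\[
\kappa=\nu^{-1}R^{F'\cup\ell_+}(\gamma^{\ell_+})^{-1}(R^{F'})^{-1}\nu\ \in\cP(\ell_+).
\]

\begin{proposition}\label{prop:relations}
At $s=2\pi$ we have, for $j=1,2$,
\[
[t_3,t_j]=\Ad(u_{3j})\gamma_{3j},\qquad[t_1,t_2]=\Ad(u_{12})\kappa\gamma_{12},\qquad\kappa=\Ad(z)\,\tau_3\kappa\tau_3^{-1}.
\]
Here $u_{31},u_{32},u_{12},z$ are almost local gauge-invariant unitaries in $\cB$, with
\[
\vac(u_{ij})=1,\qquad\psi(z)=1,\qquad\vac(z)=\ee(-\omega(q_0)).
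\]
\end{proposition}

\begin{proof}
As paths, $[\tau_3',\tau'_j]=\gamma_{3j}$ and
\[
[\tau_1',\tau_2']=\nu^{-1}\sigma(\tau_2\sigma\tau_2^{-1})^{-1}\nu\gamma_{12}=\nu^{-1}R^F(\gamma^\ell)^{-1}(R^{F'})^{-1}\nu\gamma_{12}.
\]
The last expression is congruent to $\kappa\gamma_{12}$ modulo $\cP(\ell_-)$. By \eqref{eq:t}, the paths $[t_3,t_j]\gamma_{3j}^{-1}$ and $[t_1,t_2](\kappa\gamma_{12})^{-1}$ therefore lie in both $\cP(\ell_+)$ and $\cP(\ell_-)$. Parts (c) and (d) of Lemma \ref{lem:paths} give the first two relations.

Let $V=F'\cup\ell_+$, so that $V+e_3=V\setminus\{0\}$. At $s=2\pi$ the factor $\gamma^{\ell_+}$ disappears, and
\[
\kappa(\tau_3\kappa\tau_3^{-1})^{-1}=\nu^{-1}R^V(R^{V\setminus\{0\}})^{-1}\nu.
\]
By \eqref{eq:quotient}, the path $R^V(R^{V\setminus\{0\}})^{-1}$ has the single generating term $R_s^{V\setminus\{0\}}(r_0(s))$. This term is sharp with value $\omega(q_0)$ in $\omega$ and with value $0$ in $\vac$. Solving the differential equation as in Lemma \ref{lem:paths}(d), the endpoint is $\Ad y$ with $\omega(y)=\ee(\omega(q_0))$ and $\vac(y)=1$. Take $z=\ee(-\omega(q_0))\nu_{2\pi}^{-1}(y)$.
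\end{proof}

From now on, the letter naming a path denotes its endpoint.

\section{Monopoles}
\label{sec:monopoles}

We now use invertibility to show that the flux line can end, and that it can do so in only one superselection sector.

\subsection{States which agree at infinity}
Write $\|\phi-\phi'\|_V$ for the norm of $\phi-\phi'$ on $\cA_V$. For even states, write $\phi\approx\phi'$ \textbf{on} $V$ if there are $\epsilon\in(0,\frac12]$ and a rapidly decaying function $\lambda$ with
\[
\|\phi-\phi'\|_{B_{\epsilon|v|}(v)}\le\lambda(|v|)\qquad\text{for all }v\in V.
\]
We call $(\epsilon,\lambda)$ the \textbf{type} of the relation. Throughout this section, the types and constants in a conclusion depend only on the types assumed and on the uniform bounds for $\omega$. In particular they do not depend on $x$.

The relation $\approx$ is transitive. By \eqref{eq:QL} it is preserved when the same quasi-local automorphism is applied to both states. By Lemma \ref{lem:paths}(a), if $\alpha\in\cP(V)$ then $\phi\circ\alpha\approx\phi$ on $\{v:\dist(v,V)\ge|v|\}$.

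Put $U=\{v_3\ge0\}$ and $\Sigma=\{|v_3|\le|v|/2\}$. Each $v\in\Sigma$ has distance at least $|v|$ from $S$ or from $F$. So \eqref{eq:nu} gives
\begin{equation}\label{eq:equator}
\psi_x\approx\omega_x\quad\text{on }\Sigma.
\end{equation}

\begin{definition}
A \textbf{monopole over} $x$ is an even state $\chi$ of $\cA$ with $\chi\approx\psi_x$ on $U$ and $\chi\approx\omega_x$ on $U^c$.
\end{definition}

The pairs $(x,\chi)$ with $\chi$ a monopole of a fixed type form a compact set. If $\chi$ is a monopole, then $\chi\circ\gamma_\theta$ is one of the same type. So is $\chi\circ\Ad u$ for a local homogeneous unitary $u$, with a type depending on $u$.

If $\chi$ is a family of monopoles of one type, so is $\chi\cdot t_j$. Indeed, by \eqref{eq:t},
\[
\chi\cdot t_j\approx\chi\cdot\tau_j'\approx\psi\cdot\tau'_j=\psi\ \text{ on }U,\qquad\chi\cdot t_j\approx\chi\cdot\tau_j\approx\omega\ \text{ on }U^c.
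\]

For the next two proofs, fix $x$ and put $\hat\phi=(\phi\otimes\omega'_x)\circ\alpha_x$. Then $\hat\omega=\vac$ and $\hat\psi=\vac\circ\hat\nu$, where $\hat\nu=\alpha_x^{-1}(\nu_x\otimes\mathrm{id})\alpha_x$ is quasi-local. Let $P_u$ be the projection onto the empty state at $u$. We need two facts about even states of $\cA\otimes\cA'$.

The first is the estimate
\begin{equation}\label{eq:gentle}
\bigl\|\phi-\phi|_{V^c}\otimes\vac|_V\bigr\|\le4\Bigl(\sum_{u\in V}\phi(1-P_u)\Bigr)^{1/2}.
\end{equation}
It suffices to prove it for finite $V$. Put $P=\prod_{u\in V}P_u$. By Cauchy--Schwarz, $\|\phi-\phi(P\cdot P)\|\le2\phi(1-P)^{1/2}$. Emptying $V$ is a contraction on functionals which fixes $\phi(P\cdot P)$, and \eqref{eq:gentle} follows.

The second is a \textbf{gluing principle}. If $\phi\approx\vac$ and $\phi'\approx\vac$ on $\Sigma$, then $\phi|_U\otimes\phi'|_{U^c}$ is $\approx\phi$ on $U$ and $\approx\phi'$ on $U^c$. To see this, note that a ball $B_{\epsilon|v|}(v)$ meeting both $U$ and $U^c$ has its center in $\Sigma$. On such a ball all three states are close to the product state $\vac$. Replacing $U$ by $U\cup B_R$ in the tensor product does not affect the estimates at $|v|>2R$.

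\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
Two monopoles $\chi,\chi'$ over the same point satisfy
\begin{equation}\label{eq:rigid}
\|\chi-\chi'\|_{B_R^c}=O(R^{-\infty}),\qquad\|\chi-\chi'\|\le\|\chi-\chi'\|_{B_R}+O(R^{-\infty}).
\end{equation}
Consequently they are quasi-equivalent, and $\|\chi-\chi'\|$ is a weak$^*$ continuous function on the set of triples $(x,\chi,\chi')$ of a fixed type.
\end{proposition}

\begin{proof}
By \eqref{eq:QL}, the two estimates pass through a quasi-local automorphism at the cost of doubling $R$. So it suffices to prove them for $\hat\chi$ and $\hat\chi'$.

Suppose first that $\phi$ and $\phi'$ are $\approx\vac$ on $B_{2R}^c$. By \eqref{eq:gentle}, each is within $O(R^{-\infty})$ of its restriction to $B_{2R}$ tensored with $\vac$. So they satisfy \eqref{eq:rigid} at radius $2R$. Applying $\hat\nu$, two states which are $\approx\hat\psi$ on $B_{2R}^c$ satisfy \eqref{eq:rigid} at radius $4R$.

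Now let $W=U\cup B_R$, and put
\[
\phi=\hat\chi|_W\otimes\hat\psi|_{W^c},\qquad\phi'=\hat\chi'|_W\otimes\hat\psi|_{W^c}.
\]
By \eqref{eq:equator} and the gluing principle, both are $\approx\hat\psi$ on $B_{2R}^c$, with a type independent of $R$. So they satisfy \eqref{eq:rigid} at radius $4R$. On the other hand, \eqref{eq:gentle} puts $\hat\chi$ within $O(R^{-\infty})$ of $\hat\chi|_W\otimes\vac|_{W^c}$, and likewise for $\hat\chi'$. Hence for every $V$,
\[
\|\phi-\phi'\|_V=\|\hat\chi-\hat\chi'\|_{V\cap W}\le\|\hat\chi-\hat\chi'\|_V\le\|\phi-\phi'\|_V+O(R^{-\infty}).
\]
This proves \eqref{eq:rigid}.

The center of $\cA^{**}$ lies in the weak closure of the relative commutant of the matrix algebra $\cA_{B_R}$. The even part of that commutant is the even part of $\cA_{B_R^c}$. So the first estimate shows that the even states $\chi,\chi'$ agree on the center, and they are quasi-equivalent. The second estimate exhibits $\|\chi-\chi'\|$ as a uniform limit of the continuous functions $\|\chi-\chi'\|_{B_R}$.
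\end{proof}

\subsection{Pure monopoles}

\begin{proposition}\label{prop:exist}
There is a type such that every $x\in X$ has a pure monopole of that type. The set $Z$ of pairs $(x,\chi)$ with $\chi$ a pure monopole of that type is compact.
\end{proposition}

\begin{proof}
Transport $\hat\psi|_U\otimes\vac|_{U^c}$ by $\alpha_x^{-1}$ and restrict it to $\cA$. By the gluing principle this gives a monopole $\chi_0$, of a type independent of $x$.

For an even state $\chi$ of $\cA$, define
\[
\eta_u(\chi)=1_{U\cup\Sigma}(u)\,\hat\chi\bigl(\hat\nu^{-1}(1-P_u)\bigr)+1_{U^c\cup\Sigma}(u)\,\hat\chi(1-P_u).
\]
These functions are nonnegative, affine and continuous. By \eqref{eq:equator}, $\eta_u(\chi_0)\le\lambda(|u|)$ for a positive rapidly decaying $\lambda$ independent of $x$. Conversely, if $\eta_u(\chi)$ decays rapidly then $\chi$ is a monopole. This follows from \eqref{eq:gentle}, since a ball $B_{|v|/4}(v)$ lies in $U\cup\Sigma$ for $v\in U$ and in $U^c\cup\Sigma$ for $v\in U^c$.

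The function $\sum_u\lambda(|u|)^{-1/2}\eta_u$ is affine and lower semicontinuous, and at $\chi_0$ it is at most $\sum_u\lambda(|u|)^{1/2}$. It attains its minimum at an extreme point $\chi$ of the set of even states. This $\chi$ is a monopole of a type independent of $x$.

We claim that $\chi$ is pure. By extremality, the even part of the commutant of its GNS representation consists of scalars. If $\chi$ is not pure, the commutant is therefore spanned by $1$ and one odd self-adjoint unitary. The representation is then a sum of two inequivalent irreducible ones, exchanged by $\gamma_\pi$. But each $\chi\circ\gamma_\theta$ is quasi-equivalent to $\chi$ by Proposition \ref{prop:rigid}, so each $\gamma_\theta$ permutes these two classes. Then $\gamma_\pi=\gamma_{\pi/2}^2$ fixes both, a contradiction.

Thus all monopoles over $x$ are normal states of one irreducible representation $\pi_x$, in which the grading is implemented. By the Kaplansky density theorem, every even unitary operator on its Hilbert space is a strong$^*$ limit of local even unitaries.

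It remains to show that a limit $(x,\chi)$ of points $(x_n,\chi_n)\in Z$ has $\chi$ pure. For a local even unitary $u$, purity of $\chi_n$ gives
\[
\|\chi_n\circ\Ad u-\chi_n\|^2=4(1-|\chi_n(u)|^2).
\]
By Proposition \ref{prop:rigid} this identity passes to $\chi$. Let $p$ be an even rank-one eigenprojection of the density matrix of $\chi$, with eigenvalue $t>0$. Letting $u$ tend to $1-2p$ gives $0=1-(1-2t)^2$. So $t=1$.
\end{proof}

\subsection{Continuous families}
Let $Y$ be a totally disconnected compact metrizable space with a continuous map to $X$, and put $\cB_Y=C(Y,\cA)$. A \textbf{monopole family} is a continuous family $(\chi_y)_{y\in Y}$ of pure monopoles of one type, with $\chi_y$ lying over the image of $y$. Its GNS construction is a Hilbert $C(Y)$-module $\cM$ with a cyclic vector $\Psi$ and a faithful action of $\cB_Y$.

The fibers of $\cM$ are irreducible. So by Schur's lemma, \emph{a $\cB_Y$-linear isometry of $\cM$ is multiplication by a function in $C(Y,\bT)$}.

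Let $t$ be an automorphism of $\cB_Y$ preserving $C(Y)$. A \textbf{lift} of $t$ is an additive bijection $\tilde t$ of $\cM$ with $\tilde t(A\xi)=t(A)\tilde t\xi$ and $\langle\tilde t\xi,\tilde t\xi'\rangle=t\langle\xi,\xi'\rangle$.

\begin{proposition}\label{prop:families}
\leavevmode
\begin{enumerate}
\item[(a)] The modules of any two monopole families over $Y$ are unitarily equivalent as $\cB_Y$-modules. If $\chi\cdot t$ is a monopole family, then $t$ has a lift.
\item[(b)] The gauge action lifts to a strongly continuous representation $\theta\mapsto\Gamma_\theta$ of $\bR/2\pi\bZ$ on $\cM$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use an elementary fact about phases. If two unit vectors both have real inner product at least $\frac14$ with a third, then their distance is at most a constant times the norm distance between their states.

(a) Let $\chi'$ be the second family. In each fiber, $\chi'_y$ is the state of a homogeneous unit vector. By Kaplansky density, such vectors are approximated by vectors $u\Psi_y$ with $u$ a local homogeneous unitary. The states of $u\Psi$ form a monopole family, so their norm distance from $\chi'$ is continuous on $Y$, by Proposition \ref{prop:rigid}.

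Hence every point has a clopen neighborhood, and a choice of $u$, on which $\chi'_y$ is the state of a unique unit vector $\Psi'_y$ with $\langle u\Psi_y,\Psi'_y\rangle>\frac12$. Near any point of this neighborhood we can choose $u'$ so that the state of $u'\Psi$ is as close to $\chi'$ as we like. After multiplication by a continuous phase, $u'\Psi$ has positive inner product with $u\Psi$, and is then close to $\Psi'$. So $\Psi'$ is a continuous section. Patching over a clopen partition gives $\Psi'\in\cM$ with states $\chi'$. It is cyclic in every fiber, hence cyclic, which proves the first assertion.

If $\chi'=\chi\cdot t$, then $A\Psi'\mapsto t(A)\Psi$ is a lift of $t$.

(b) It suffices to work on a clopen neighborhood of a given point $y_0$. By Proposition \ref{prop:rigid}, $\|\chi_y\circ\gamma_\theta-\chi_y\circ\gamma_{\theta'}\|$ is jointly continuous in $(y,\theta,\theta')$. So on the fiber at $y_0$, $\gamma$ is implemented by a continuous projective representation of the circle. Such a representation lifts to a unitary one \cite{Ba}, and so has an eigenvector, which is homogeneous. Approximate this eigenvector by the value at $y_0$ of $\Phi=u\Psi$, with $u$ as in (a). On a small neighborhood of $y_0$, the states of $\Phi$ are then as nearly gauge-invariant in norm as we like.

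By (a), each $\gamma_\theta$ has a lift $V_\theta$. We normalize it by $\langle\Phi,V_\theta\Phi\rangle>0$. The fact about phases shows that $V_\theta\Phi$ is close to $\Phi$ and continuous in $\theta$. Since $\Phi$ is cyclic, $V_\theta$ is strongly continuous. Therefore $V_\theta V_{\theta'}=e^{i\vartheta(\theta,\theta')}V_{\theta+\theta'}$, where $\vartheta$ is a small continuous $2$-cocycle with values in $C(Y,\bR)$. Let $\bar\vartheta(\theta)$ be the mean of $\vartheta(\theta,\cdot)$ over the circle. Averaging the cocycle identity shows that $\Gamma_\theta=e^{-i\bar\vartheta(\theta)}V_\theta$ is a representation.
\end{proof}

\section{Integrality of the density in dimension three}
\label{sec:integrality}

We can now prove the main theorem. We first obtain an identity of phases on a totally disconnected extension of $X$, and then show that the resulting integral classes come from $X$.

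\subsection{Translating a monopole}
Choose a continuous surjection $c\mapsto(x(c),\chi(c))$ from the Cantor set $C$ onto the space $Z$ of Proposition \ref{prop:exist}. Let
\[
Y=\bigl\{(c_v)\in C^{\bZ^3}:x(c_v)=T^vx(c_0)\text{ for all }v\bigr\},
\]
with the shift action. Then $Y$ is compact and totally disconnected, and $(c_v)\mapsto x(c_0)$ is an equivariant surjection $\pi\colon Y\to X$. The states $\chi(c_0)$ form a monopole family $\chi$ over $Y$, with module $\cM$. We pull back everything in section \ref{sec:flux} to $\cB_Y$.

By Proposition \ref{prop:families}, choose lifts $\tilde t_1,\tilde t_2,\tilde t_3$ and $\Gamma_\theta$, and put $\Gamma_{ij}=\Gamma_{2\pi\Theta_{ij}}$. Since $t_j$ commutes with $\gamma$, the commutator $[\tilde t_j,\Gamma_\theta]$ is a function on $Y$, and it is a continuous character of $\theta$. Thus
\begin{equation}\label{eq:n}
\tilde t_j\Gamma_\theta\tilde t_j^{-1}=e^{i\theta n_j}\Gamma_\theta,\qquad n_j\in C(Y,\bZ).
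\end{equation}

The automorphism $\kappa$ has a preferred lift. Put $z_k=\tau_3^k(z)$. It is almost local at $ke_3$ and satisfies $\psi(z_k)=1$. Since $\chi\approx\psi$ on $U$, we get $\|(z_k-1)\Psi\|=O(k^{-\infty})$. The same holds with $A\Psi$ in place of $\Psi$, for local $A$. So the strong limit
\[
\tilde\kappa=\lim_{N\to\infty}z_0z_1\cdots z_{N-1}
\]
exists and is an isometry of $\cM$. By Proposition \ref{prop:relations}, $\kappa=\Ad(z_0\cdots z_{N-1})\,\tau_3^N\kappa\tau_3^{-N}$, and the last factor tends pointwise to the identity because $\kappa\in\cP(\ell_+)$. Hence
\begin{equation}\label{eq:kappa}
\tilde\kappa A=\kappa(A)\tilde\kappa,\qquad\tilde t_3\tilde\kappa\tilde t_3^{-1}=z^{-1}\tilde\kappa,\qquad\tilde\kappa\Gamma_\theta=\Gamma_\theta\tilde\kappa.
\end{equation}

Put $w_{12}=u_{12}\tilde\kappa$ and $w_{3j}=u_{3j}$. Proposition \ref{prop:relations} and Schur's lemma give $f_{ij}\in C(Y,\bT)$ with
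\begin{equation}\label{eq:f}
[\tilde t_i,\tilde t_j]=f_{ij}\,w_{ij}\,\Gamma_{ij},\qquad(i,j)=(1,2),(3,1),(3,2).
\end{equation}
Set $f_{ji}=f_{ij}^{-1}$. We regard $n$ and $f$ as Koszul cochains of degrees $1$ and $2$, writing circle-valued cochains multiplicatively.

\begin{proposition}\label{prop:cocycle}
We have $\delta n=0$ and $\ee\bigl(\omega(q_0)+\Theta\wedge n\bigr)\cdot\delta f=1$.
\end{proposition}

\begin{proof}
The right side of \eqref{eq:f} commutes with $\Gamma_\theta$. So \eqref{eq:n} gives $n_i+\tau_in_j=n_j+\tau_jn_i$, which is $\delta n=0$.

Let $\cU$ be the group of gauge-invariant unitaries of $\cB_Y$. The map $\vac\colon\cU\to C(Y,\bT)$ is a homomorphism which is the identity on $C(Y,\bT)$. Its kernel $\cU_0$ is normalized by the $\tilde t_j$ and the $\Gamma_\theta$. We compute $\tilde t_3L\tilde t_3^{-1}$ modulo $\cU_0$ in two ways, where $L=[\tilde t_1,\tilde t_2]$. Note that $L$ commutes with $C(Y)$ and with $\Gamma_\theta$.

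First, \eqref{eq:f} gives $\tilde t_3\tilde t_j\tilde t_3^{-1}\equiv f_{3j}\Gamma_{3j}\tilde t_j$. Using \eqref{eq:n},
\[
\tilde t_3L\tilde t_3^{-1}\equiv[f_{31}\Gamma_{31}\tilde t_1,\ f_{32}\Gamma_{32}\tilde t_2]=\frac{f_{31}\,\tau_1f_{32}}{f_{32}\,\tau_2f_{31}}\ \ee(\Theta_{32}n_1-\Theta_{31}n_2)\,L.
\]
Second, $L=f_{12}u_{12}\tilde\kappa\Gamma_{12}$, and $z^{-1}\equiv\ee(\omega(q_0))$ by Proposition \ref{prop:relations}. Using \eqref{eq:n} and \eqref{eq:kappa},
\[
\tilde t_3L\tilde t_3^{-1}\equiv\frac{\tau_3f_{12}}{f_{12}}\ \ee\bigl(\omega(q_0)+\Theta_{12}n_3\bigr)\,L.
\]
Since $\cU_0\cap C(Y,\bT)=\{1\}$, the two scalar factors are equal. Rearranging gives
\[
\ee\bigl(\omega(q_0)+\Theta_{23}n_1+\Theta_{31}n_2+\Theta_{12}n_3\bigr)\,\frac{\tau_1f_{23}}{f_{23}}\,\frac{\tau_2f_{31}}{f_{31}}\,\frac{\tau_3f_{12}}{f_{12}}=1.\qedhere
\]
\end{proof}

\subsection{Descent to the hull}
Let $Y_r$ be the fiber product of $r+1$ copies of $Y$ over $X$. It is compact and totally disconnected. Let $\cd$ be the alternating sum of the pullbacks along the projections $Y_{r+1}\to Y_r$. It commutes with $\delta$. The next lemma is a case of cohomological descent \cite[\S5.3]{De}.

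\begin{lemma}\label{lem:descent}
Suppose that cochains $N_r\in\bigwedge^{k-r}\bZ^3\otimes C(Y_r,\bZ)$, for $0\le r\le k$, satisfy
\[
\delta N_0=0,\qquad\cd N_r=\pm\delta N_{r+1}\quad(r<k),\qquad\cd N_k=0.
\]
Then $[N_0]\in H^k(\bZ^3;C(Y,\bZ))$ is the pullback of a class in $\check H^k(\Omega;\bZ)$.
\end{lemma}

\begin{proof}
Let $\mathcal F^r$ be the direct image on $X$ of the constant sheaf $\bZ$ on $Y_r$. Its stalk at $x$ is $C((\pi^{-1}x)^{r+1},\bZ)$. Inserting a fixed point of $\pi^{-1}x$ contracts the augmented complex of stalks, so $\bZ\to\mathcal F^*$ is an equivariant resolution. Each $\mathcal F^r$ is acyclic, since $Y_r$ is compact and totally disconnected. Hence the double complex $\bigwedge^*\bZ^3\otimes C(Y_*,\bZ)$ computes $\check H^*(\Omega;\bZ)$, and projection to $r=0$ induces pullback along $\pi$. After changing some signs, $(N_r)$ is a total cocycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
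Superscripts will denote pullbacks along coordinate projections, so that $\cd n=n^1-n^0$. The modules $\cM^0,\cM^1$ over $Y_1$ come from monopole families over the same points of $X$. Proposition \ref{prop:families} gives a $\cB_{Y_1}$-linear unitary $I\colon\cM^0\to\cM^1$. By Schur's lemma,
\[
I\,\tilde t_j^{\,0}I^{-1}=g_j\,\tilde t_j^{\,1},\qquad I\,\Gamma^0_\theta I^{-1}=e^{i\theta p}\,\Gamma^1_\theta,\qquad I^{12}I^{01}=l\,I^{02},
\]
with $g_j\in C(Y_1,\bT)$, $p\in C(Y_1,\bZ)$ and $l\in C(Y_2,\bT)$.

Each $w_{ij}$ is a strong limit of elements pulled back from $C(X,\cA)$, so $Iw_{ij}^0I^{-1}=w_{ij}^1$. Conjugating \eqref{eq:n} and \eqref{eq:f} by $I$ therefore gives
\[
\cd n+\delta p=0,\qquad\cd f\cdot\delta g=\ee(\Theta p).
\]
Next, conjugate $\Gamma_\theta^0$ and $\tilde t_j^{\,0}$ by the two sides of $I^{12}I^{01}=lI^{02}$, and bracket $I^{23}I^{12}I^{01}$ in both ways. This gives
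\[
\cd p=0,\qquad\cd g\cdot\delta l=1,\qquad\cd l=1.
\]
In particular, Lemma \ref{lem:descent} applies to $(n,p)$. So $-[n]$ is the pullback of a class $b\in\check H^1(\Omega;\bZ)$.

Since the $Y_r$ are totally disconnected, we can write $f=\ee(\mathsf f)$, $g=\ee(\mathsf g)$ and $l=\ee(\mathsf l)$ with continuous real cochains. By Proposition \ref{prop:cocycle} and the relations above, the cochains
\[
N_0=\omega(q_0)+\Theta\wedge n+\delta\mathsf f,\qquad N_1=\cd\mathsf f+\delta\mathsf g-\Theta p,\qquad N_2=\cd\mathsf g+\delta\mathsf l,\qquad N_3=\cd\mathsf l
\]
are integer-valued. The function $\omega(q_0)$ comes from $X$, so $\cd\omega(q_0)=0$. It follows that
\[
\cd N_0=-\Theta\wedge\delta p+\delta\cd\mathsf f=\delta N_1,\qquad\cd N_1=\delta N_2,\qquad\cd N_2=\delta N_3,\qquad\cd N_3=0.
\]
Also $\delta N_0=0$ for reasons of degree. So $[N_0]$ is the pullback of a class $a\in\check H^3(\Omega;\bZ)$.

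Let $\mu$ be an invariant probability measure on $X$. By amenability of $\bZ^3$, it is the image of an invariant probability measure on $Y$. Integrate the definition of $N_0$ against that measure. The term $\delta\mathsf f$ contributes zero, and naturality of the Ruelle--Sullivan map gives
\[
C_\mu(a)=\rho_\mu-\Theta\wedge C_\mu(b).\qedhere
\]
\end{proof}

\subsection{Gap labels}
\label{subsec:labels}
We finish by spelling out the theorem for the usual classes of materials, and by noting its limits.

\begin{corollary}[Tilings]\label{cor:tilings}
Let $X$ be totally disconnected. If $\Theta=0$, the densities of invertible insulators over $X$ generate exactly the frequency module $\mu(C(X,\bZ))$. For general $\Theta$ they lie in the magnetic frequency group of \cite{BM},
\[
\mu(C(X,\bZ))+\Theta_{23}M_1+\Theta_{31}M_2+\Theta_{12}M_3.
\]
Here $M_k$ is the image under $\mu$ of the $\bZ^3$-invariant elements of $C(X,\bZ)/(\tau_k-1)C(X,\bZ)$.
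\end{corollary}

\begin{proof}
Represent $b$ by an integer cocycle $(b_1,b_2,b_3)$ on $X$. The identity $(\tau_j-1)b_k=(\tau_k-1)b_j$ shows that $\mu(b_k)\in M_k$, so the containments follow from Theorem \ref{thm:main}. Conversely, let $O\subset X$ be clopen, and take $m=1$ and $h_0=(1-2\cdot1_O)q_0$. The ground state is a product state of density $\mu(O)$.
\end{proof}

By Example \ref{ex:free}, this contains the three-dimensional gap-labeling theorem of \cite{BKL} and its magnetic version \cite{BM}, with a proof that uses no $K$-theory. As an illustration, the product of three Fibonacci subshifts has frequency module $\bZ[\frac{1+\sqrt5}2]$. In zero field, no interaction can make it an invertible insulator of density $\frac12$.

\begin{corollary}[Crystals]\label{cor:crystals}
A translation-invariant invertible insulator on $\bZ^3$ has density in $\bZ+\Theta_{23}\bZ+\Theta_{31}\bZ+\Theta_{12}\bZ$. In zero field, the number of electrons per unit cell is an integer.
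\end{corollary}

\begin{proof}
Take $X$ to be a point.
\end{proof}

\begin{corollary}[Incommensurate potentials]
Let $X=\bT^k$ with Haar measure, and let $T_j$ be translation by the $j$th column of a real $k\times3$ matrix $A$. If $\Theta=0$, the density of an invertible insulator is an integer combination of the $3\times3$ minors of the matrix obtained by stacking the $3\times3$ identity on $A$.
\end{corollary}

\begin{proof}
The hull is $\bT^{3+k}$ with a linear flow. Its integral cohomology is represented by constant forms with integer coefficients, and $C_\mu$ restricts these forms to the orbits.
\end{proof}

This is the filling rule predicted in \cite{EHPG}, here for lattice models. The next example, a variant of the models in \cite{LBKS}, shows that a gap alone does not imply any of these conclusions.

\begin{example}[A fractional density]\label{ex:fractional}
In each horizontal layer of $\bZ^3$, orient the edges positively. Place a register $N_e\in\{0,1,2\}$ on each edge and a register $N_v\in\{0,1,2,3\}$ on each vertex. Realize the value $N$ by a state of $2N$ electrons, and penalize all other on-site states. Penalize also the failure of
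\[
3N_v+\sum_{e\text{ leaving }v}N_e+2\sum_{e\text{ entering }v}N_e=10.
\]
This constraint says that the divergence of $(N_e)$ is $1$ modulo $3$, and it then determines $N_v$. Where the constraints hold, one can add the boundary of a square to $(N_e)$ modulo $3$ and readjust the four $N_v$. Summing the four constraints shows that this move conserves charge. Add projections enforcing invariance under these moves.

The result is a stack of $\bZ/3$ quantum double models written in other variables. It is a commuting projection model with a unique frustration-free ground state \cite{FN}, so this state is an insulator over a point. Averaging the constraint shows that its density is $20/3$.
\end{example}

Two questions remain outside our argument. The class $b$ records how the charge of a monopole changes as it moves. We expect $C_\mu(b)$ to be the Hall conductivity vector, but we have not proved this. The proof also depends on the flux being a line, so that cutting it leaves a point defect. In dimension four the flux is a sheet, and Proposition \ref{prop:rigid} has no evident analogue. This is the same dimension in which \cite{LRT} found the Chern character to lose its integrality.

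\begin{thebibliography}{SHVW}

\bibitem[AKS]{AKS} A. Artymowicz, A. Kapustin and N. Sopenko, \emph{Quantization of the higher Berry curvature and the higher Thouless pump}, arXiv:2305.06399.

\bibitem[Ba]{Ba} V. Bargmann, \emph{On unitary ray representations of continuous groups}, Ann. of Math. \textbf{59} (1954), 1--46.

\bibitem[BBDF]{BBDF} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, \emph{Rational indices for quantum ground state sectors}, arXiv:2001.06458.

\bibitem[Be]{Be} J. Bellissard, \emph{$K$-theory of $C^*$-algebras in solid state physics}, Lecture Notes in Phys. \textbf{257}, Springer, 1986, 99--156.

\bibitem[BKL]{BKL} J. Bellissard, J. Kellendonk and A. Legrand, \emph{Gap-labelling for three-dimensional aperiodic solids}, C. R. Acad. Sci. Paris S\'er. I \textbf{332} (2001), 521--525.

\bibitem[BM]{BM} M. T. Benameur and V. Mathai, \emph{Gap-labelling conjecture with nonzero magnetic field}, Adv. Math. \textbf{325} (2018), 116--164.

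\bibitem[BST]{BST} S. Bachmann, J. Shapiro and C. Tauber, \emph{The index of a pair of pure states and the interacting integer quantum Hall effect}, arXiv:2507.10807.

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[EHPG]{EHPG} D. V. Else, S.-J. Huang, A. Prem and A. Gromov, \emph{Quantum many-body topology of quasicrystals}, arXiv:2103.13393.

\bibitem[EN]{EN} D. V. Else and C. Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B \textbf{90} (2014), 235137.

\bibitem[FN]{FN} L. Fiedler and P. Naaijkens, \emph{Haag duality for Kitaev's quantum double model for abelian groups}, Rev. Math. Phys. \textbf{27} (2015), 1550021.

\bibitem[Ha]{Ha} M. B. Hastings, \emph{Lieb--Schultz--Mattis in higher dimensions}, Phys. Rev. B \textbf{69} (2004), 104431.

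\bibitem[Ja]{Ja} R. Jackiw, \emph{Three-cocycle in mathematics and physics}, Phys. Rev. Lett. \textbf{54} (1985), 159--162.

\bibitem[KP]{KP} J. Kellendonk and I. F. Putnam, \emph{The Ruelle--Sullivan map for actions of $\bR^n$}, Math. Ann. \textbf{334} (2006), 693--711.

\bibitem[KS1]{KS1} A. Kapustin and N. Sopenko, \emph{Hall conductance and the statistics of flux insertions in gapped interacting lattice systems}, arXiv:2006.14151.

\bibitem[KS2]{KS2} A. Kapustin and N. Sopenko, \emph{Local Noether theorem for quantum lattice systems and topological invariants of gapped states}, J. Math. Phys. \textbf{63} (2022), 091903.

\bibitem[LBKS]{LBKS} M. Levin, F. J. Burnell, M. Koch-Janusz and A. Stern, \emph{Exactly soluble models for fractional topological insulators in two and three dimensions}, Phys. Rev. B \textbf{84} (2011), 235145.

\bibitem[LRT]{LRT} J. Liu, J. Rosenberg and R. Trevi\~no, \emph{New results on tilings via cup products and Chern characters on tiling spaces}, arXiv:2409.18789.

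\bibitem[Ma]{Ma} H. Matui, \emph{HK and GL}, arXiv:2607.00577.

\bibitem[NS]{NS} B. Nachtergaele and R. Sims, \emph{A multi-dimensional Lieb--Schultz--Mattis theorem}, Comm. Math. Phys. \textbf{276} (2007), 437--472.

\bibitem[NSY]{NSY} B. Nachtergaele, R. Sims and A. Young, \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp. Math. \textbf{717} (2018), 93--115.

\bibitem[SHVW]{SHVW} X.-Y. Song, Y.-C. He, A. Vishwanath and C. Wang, \emph{Electric polarization as a nonquantized topological response and boundary Luttinger theorem}, Phys. Rev. Research \textbf{3} (2021), 023011.

\bibitem[SW]{SW} L. Sadun and R. F. Williams, \emph{Tiling spaces are Cantor set fiber bundles}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 307--316.

\end{thebibliography}
\end{document}
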